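\documentclass[oneside,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{question}[definition]{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Dom}{\mathfrak{A}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\VV}{\mathsf{V}}
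\newcommand{\NN}{\mathbf{N}}
\newcommand{\LL}{\mathrm{L}^2}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leb}{\mathrm{leb}}
\newcommand{\conv}{\rightsquigarrow}

\begin{document}
\title[The spectrum of the stochastic heat flow]{The spectrum of the stochastic heat flow:\\ chaos expansion of a three-dimensional black noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical two-dimensional stochastic heat flow is shown to generate a black noise over three-dimensional space-time, and the spectral resolution of this noise is found in full. The spectrum is simple. Every square-integrable functional of the flow has a unique chaos expansion, in which the finite sets of Wiener and It\^o are replaced by Cantor sets with an explicit law.

The noise does not depend on the coupling parameter: the flow at any one value of the parameter is an explicit function of the flow at any other. In particular the noise is scale invariant. Its homogeneous self-joinings are exactly the scaling limits of Ornstein--Uhlenbeck couplings, so that it has no non-trivial homogeneous subnoise.
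\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A noise attaches $\sigma$-fields to domains, independent ones to disjoint domains, in such a way that the $\sigma$-field of a union is generated by those of the parts. The general theory, due to Tsirelson \cite{Ts14} and carried on by Vidmar \cite{V}, rests on the spectral resolution, that is, on the joint diagonalization of the conditional expectations. For a classical noise this is a chaos expansion whose spectral points are finite sets, and a standard form is given in \cite[Subsection~8.2]{V}. For the black noises discovered by Tsirelson and Vershik \cite{TV} the general theory says that a resolution exists, but does not exhibit it.

The known examples leave two gaps. The homogeneous black noises in the literature live in dimension one or two. The two-dimensional ones come from critical percolation \cite{SS}, the Brownian web \cite{EF} and the directed landscape \cite{HP,GGH}, and examples in higher dimension are asked for in \cite[Subsection~2.3]{V}. Moreover, the work on their spectra concerns the spectral measures of particular random variables, or the size of the spectral sets \cite{Ts04,GPS}. We know of no homogeneous black noise in the literature whose whole $\LL$-space has been resolved explicitly.

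Both gaps are filled here by one natural model, the critical two-dimensional stochastic heat flow. It was constructed by Caravenna, Sun and Zygouras \cite{CSZ23} as the scaling limit of directed polymers, and characterized by Tsai \cite{Tsai}. It depends on a real parameter $\theta$. Gu and Tsai \cite{GT}, confirming a conjecture of \cite{HP}, proved that it is a black noise in the time variable. We prove the following.
\begin{itemize}[leftmargin=0.6cm]
\item The $\LL$-space of the flow is the $\LL$-space of an explicit measure on Cantor subsets of space-time, and the flow has a closed-form expansion in it (Theorem~\ref{thm:chaos}). This expansion is the scaling limit of the Wiener chaos expansion (Theorem~\ref{thm:limit}).
\item The flow generates a black noise over $\RR^3$. The expansion is its spectral resolution, and the spectrum is simple (Theorem~\ref{thm:noise}).
\item The same noise carries the flows of all parameters $\theta$, and each of them generates it (Theorem~\ref{thm:theta}). It is thus to the stochastic heat flow what white noise is to the stochastic heat equation in one space dimension. It is scale invariant (Corollary~\ref{cor:scaling}).
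\item Its homogeneous self-joinings form a single Markov semigroup, the limit of the Ornstein--Uhlenbeck semigroup (Theorem~\ref{thm:joinings}).
\end{itemize}

Three facts about the flow are quoted without proof; they are stated in Subsection~\ref{sub:flow}. Several ideas are also borrowed. That the second moment is governed by a subordinator with L\'evy measure $\dd t/t$ near zero is due to \cite{CSZ19}; see also \cite{CM}. Continuous tensor products were built from random sets in \cite{Ts00,L}, and as inductive limits over partitions in \cite{BS}. Our way of passing to the limit follows \cite{Ts04,KS}. The Taylor expansion in Proposition~\ref{prop:crp} is the one of \cite{GT}, where it serves to show that the first chaos vanishes. The new observation is that it shows the multilinear functionals of the flow to be total. Second moments then determine the whole Hilbert space, together with its factorization in space and its dependence on $\theta$.

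Each section opens with a few words on its content.

\section{Setting, notation, quoted results}

We fix the language, mostly that of \cite{V}, and list what will be used about the flow.

\subsection{Noises}
\begin{enumerate}[wide,labelindent=0pt,label=\textbf{(\alph*)},series=items]
\item\label{it:conventions} Hilbert spaces are real and sub-$\sigma$-fields are complete. Integrals are written $\PP[X]$, push-forwards $f_\star\PP$, and $\PP_x$ is the conditional expectation given the $\sigma$-field $x$, with range $\LL(x)$. For independent $x$ and $y$ we identify $\LL(x\vee y)$ with $\LL(x)\otimes\LL(y)$. A closed subspace of $\LL(\PP)$ that contains the constants and is stable under $|\cdot|$ is $\LL(x)$ for some $x$ \cite[Fact~2.1]{Ts14}.

\item Points of space-time $\RR^3=\RR\times\RR^2$ are written $z=(t,x)$, and $E^r$ is the closed $r$-neighbourhood of $E\subset\RR^3$. Our domains are the Borel sets $A\subset\RR^3$ such that
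\[
\lim_{r\downarrow0}\leb(E^r)\log(1/r)=0\quad\text{for every compact }E\subset\partial A .
\]
They form an algebra $\Dom$, invariant under invertible affine maps. It contains all boxes, bounded or not, and every Borel set whose boundary has locally upper Minkowski dimension less than three.

\item A \emph{noise over $\RR^3$} is a family of $\sigma$-fields $(N_A)_{A\in\Dom}$, together with a measure-preserving action $\Theta$ of $\RR^3$, with the following properties: $N_{A\cup B}=N_A\vee N_B$ and $N_{A\cap B}=N_A\cap N_B$; $N_A$ is independent of $N_{A^c}$; the $N_A$ with $A$ bounded generate everything; $\Theta_hN_A=N_{A+h}$. The range of $N$ is then a noise Boolean algebra. The noise is \emph{black} if it is non-trivial and $0$ is the only $X\in\LL(\PP)$ with $X=\PP_{N_A}X+\PP_{N_{A^c}}X$ for all $A$. It has \emph{simple spectrum} if the $\PP_{N_A}$ generate a maximal abelian algebra, that is, if the fibres of its spectral resolution are one-dimensional.

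\item\label{it:wiener} Under the probability $\WW$, $\xi$ is a white noise on $\RR^3$. The Wiener chaos expansion identifies $\LL(\WW)$ with the $\LL$-space of Lebesgue measure on the finite subsets $S$ of $\RR^3$. The conditional expectation $\WW_A$ given $\xi|_A$ becomes multiplication by $\one_{\{S\subset A\}}$, and the number operator $\NN$ becomes multiplication by $|S|$.
\end{enumerate}

\subsection{The stochastic heat flow}\label{sub:flow}
\begin{enumerate}[resume*=items]
\item Let $p(z)=p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ for $t>0$, and let $P_t$ be convolution with $p_t$. Fix a symmetric probability density $\varphi\in C_c^\infty(\RR^2)$. Put $\varphi^\eps=\eps^{-2}\varphi(\cdot/\eps)$, $\Phi^\eps=\varphi^\eps*\varphi^\eps$ and
\[
\beta_\eps(\theta)=\frac{2\pi}{|\log\eps|}+\frac{\pi(\theta+c_\varphi)}{|\log\eps|^2},
\]
where $c_\varphi$ is the explicit constant of \cite[Section~1.2]{GT}; its value plays no role. Let $Z^{\eps,\theta}_{s,t}(x,x')$ be the fundamental solution, from $(s,x)$ to $(t,x')$, of the It\^o equation
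\begin{equation}\label{eq:she}
\partial_tZ=\tfrac12\Delta Z+\sqrt{\beta}\,Z\,(\varphi^\eps*\xi),\qquad\beta=\beta_\eps(\theta),
\end{equation}
the convolution being in space. The letters $g,g'$ denote elements of $C_c(\RR^2)$, and $Z_{s,t}(g,g')$ is the integral of $g\otimes g'$ against a kernel $Z_{s,t}$. With $B$ a planar Brownian motion, the Wiener chaos coefficient of $Z^{\eps,\theta}_{s,t}(g,g')$ at a finite set $S\subset(s,t)\times\RR^2$ is
\begin{equation}\label{eq:wiener-kernel}
\beta^{|S|/2}\int\dd x\,g(x)\,\QQ\Big[g'(B_t)\prod_{(u,y)\in S}\varphi^\eps(B_u-y)\,\Big|\,B_s=x\Big].
\end{equation}

\item\label{it:convergence} \emph{Convergence} \cite{CSZ23,Tsai}. Let $\Omega$ be the Polish space of continuous maps from $\{(s,t):s\le t\}$ to the locally finite measures on $\RR^4$, the latter with the vague topology. As $\eps\downarrow0$, $Z^{\eps,\theta}$ converges in law in $\Omega$. The limit is the stochastic heat flow $\mathrm{SHF}(\theta)$. It inherits independence over disjoint time intervals and invariance under the space-time translations $\Theta_h$. If $Z$ is an $\mathrm{SHF}(\theta)$ and $g_r=g(\cdot/\sqrt r)$, then $r^{-1}Z_{rs,rt}(g_r,g'_r)$ defines an $\mathrm{SHF}(\theta+\log r)$.

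From now on $\theta$ is fixed, $Z^\eps=Z^{\eps,\theta}$, $\PP$ is the law of $\mathrm{SHF}(\theta)$ on $\Omega$, and $Z$ is the canonical process. For an interval $I$ with endpoints $s<t$ we let $\FF_I=\FF_{s,t}$ be generated by the $Z_{u,u'}$ with $s\le u\le u'\le t$. We write $Z_I=Z_{s,t}$ and $\FF_{I^c}=\FF_{-\infty,s}\vee\FF_{t,\infty}$, and abbreviate $\PP_{\FF_{I^c}}$ to $\PP_{I^c}$.

\item\label{it:second} \emph{Second moments} \cite{AGHH,BC,GQT,Tsai}. If $\beta=\beta_\eps(\theta)$, then for $t>0$ the operator $R^\eps_t=\exp(t(\Delta+\beta\Phi^\eps))$ converges strongly on $\LL(\RR^2)$ to the operator $R_t$ with kernel
\[
p_{2t}(q'-q)+4\pi\iint_{0<a<b<t}p_{2a}(q)\,j^\theta(b-a)\,p_{2(t-b)}(q')\,\dd a\,\dd b,\qquad j^\theta(u)=\int_0^\infty\frac{e^{\theta v}u^{v-1}}{\Gamma(v)}\,\dd v .
\]
The kernels increase with $\beta$ and the limit is continuous in $\theta$, so the same holds if $\beta=\beta_\eps(\theta+o(1))$. In the coordinates $c=(x_1+x_2)/2$ and $q=x_1-x_2$ one has
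\begin{equation}\label{eq:centre}
p_u(x_1)p_u(x_2)=p_{u/2}(c)\,p_{2u}(q).
\end{equation}
In these coordinates $\WW[Z^\eps_{0,t}\otimes Z^\eps_{0,t}]$ is the kernel of $Q^\eps_t=P_{t/2}\otimes R^\eps_t$. The flow $Z_{0,t}$ has mean $P_t$ and second moment $Q_t=P_{t/2}\otimes R_t$. Written out, the covariance of $Z_{s,t}(g_1,g_1')$ and $Z_{s,t}(g_2,g_2')$ is
\begin{equation}\label{eq:cov}
4\pi\iint_{s<a<b<t}\dd a\,\dd b\iint\dd y\,\dd y'\;j^\theta(b-a)\,p_{(b-a)/2}(y'-y)\prod_{i=1,2}P_{a-s}g_i(y)\,P_{t-b}g_i'(y').
\end{equation}

\item\label{it:fourth} \emph{A fourth moment} (\cite[Lemma~3.1]{Tsai}, in the form used in \cite[Section~2.3.1]{GT}). Let $X=Z_{s,t}(g,g')$ and $\eta>0$. There is $C<\infty$ such that
\[
\PP[(X-\PP_{I^c}X)^4]\le C|I|^{5/4}\quad\text{for all intervals }I\subset[s+\eta,t-\eta].
\]
Every exponent below $3/2$ is obtained there, and every exponent above $1$ would do here.
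\end{enumerate}

\section{The spectral space}

We introduce the measure that replaces Lebesgue measure on finite sets, and show that it factorizes in time. The flow does not appear in this section.

\begin{definition}
Under $\QQ$ let $\gamma$ be a gamma subordinator, so that $\gamma_v$ has density $u^{v-1}e^{-u}/\Gamma(v)$. Let $C$ be an independent planar Brownian motion with transition density $p_{t/2}$. Put $Y_v=(\gamma_v,C_{\gamma_v})$, and let $\mathrm{ran}_v$ be the closure of $\{Y_w:0\le w\le v\}$. Let $\KK$ be the space of compact subsets of $\RR^3$ with the Hausdorff metric, $\emptyset$ being isolated. On $\KK$ define
\begin{equation}\label{eq:mu}
\mu=\delta_\emptyset+4\pi\int_{\RR^3}\dd z\int_0^\infty\dd v\;\QQ\big[e^{\gamma_v};\,z+\mathrm{ran}_v\in\cdot\,\big].
\end{equation}
The measure $\bar\mu$ on the compact subsets of $\RR$ is defined in the same way, with $\gamma$ in place of $Y$ and $\RR$ in place of $\RR^3$.
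\end{definition}

The process $Y$ is a L\'evy process of finite variation, and it is the sum of its jumps. By \eqref{eq:centre} its L\'evy measure is
\begin{equation}\label{eq:levy}
\Lambda(\dd z)=e^{-t}t^{-1}p_{t/2}(x)\,\dd z=4\pi e^{-t}p(z)^2\,\dd z,\qquad t>0.
\end{equation}

\begin{proposition}\label{prop:mu}
The measure $\mu$ has the following properties.
\begin{enumerate}[(i)]
\item\label{mu:i} For $\mu$-a.e.\ $S\ne\emptyset$, $S$ is the graph of a continuous function over a Cantor set of times. It therefore has a first point $z_-=(t_-,x_-)$ and a last point $z_+=(t_+,x_+)$. If $n_\delta(S)$ is the number of gaps longer than $\delta$ in this Cantor set, then
\[
\ell(S):=\lim_{\delta\downarrow0}n_\delta(S)/\log(1/\delta)
\]
exists and equals the $v$ of \eqref{eq:mu}. We put $\ell(\emptyset)=0$. On $\{S\ne\emptyset\}$ the triple $(z_-,z_+,\ell)$ has density
\begin{equation}\label{eq:density}
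4\pi\,\frac{(t_+-t_-)^{\ell-1}}{\Gamma(\ell)}\,p_{(t_+-t_-)/2}(x_+-x_-),\qquad t_-<t_+,\ \ell>0.
\end{equation}
\item\label{mu:ii} If $A\in\Dom$, then $\mu$-a.e.\ $S$ misses $\partial A$.
\item\label{mu:iii} Fix a time $u$, and let $S^-$ and $S^+$ be the parts of $S$ before and after $u$. Put $p(S^-,S^+)=p(z_-(S^+)-z_+(S^-))$ if both parts are non-empty, and $p(S^-,S^+)=1$ otherwise. Then the image of $\mu$ under $S\mapsto(S^-,S^+)$ is
\[
p(S^-,S^+)^2\,\mu(\dd S^-)\,\mu(\dd S^+),
\]
restricted to the pairs with $S^-$ before $u$ and $S^+$ after $u$. The same holds for $\bar\mu$, with $1/(4\pi t)$ in place of $p(t,x)^2$.
\end{enumerate}
\end{proposition}

\begin{remark}
By \eqref{eq:density}, for all real $a$ and $s<t$,
\begin{equation}\label{eq:integrable}
\mu\big[e^{a\ell-|x_-|};\ \emptyset\ne S\subset(s,t)\times\RR^2\big]\le\mathrm{const}\int_0^\infty\frac{e^{av}(t-s)^v}{\Gamma(v+1)}\,\dd v<\infty .
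\end{equation}
In particular $\mu$ is $\sigma$-finite. Note also that $\ell(S)=\ell(S^-)+\ell(S^+)$.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:mu}]
\ref{mu:i}. The closed range of $\gamma$ on $[0,v]$ is a Cantor set whose gaps are the jumps of $\gamma$, and $\mathrm{ran}_v$ is the graph of $C$ over it. The jumps longer than $\delta$ are counted by a Poisson process at time $v\int_\delta^\infty e^{-t}t^{-1}\dd t\sim v\log(1/\delta)$. The strong law of large numbers gives $\ell=v$, and \eqref{eq:density} is then read off from \eqref{eq:mu}.

\ref{mu:ii}. Let $0<r<1/2$. Cover $\mathrm{ran}_v$ by closed balls of radius $r$, centring a new ball at the current position each time $Y$ leaves the previous one. Between two such times the jumps have total length at least $r$. So the number $M_r$ of balls is at most $1+\sum_{w\le v}\min(1,|\Delta Y_w|/r)$, and by \eqref{eq:levy}, $\QQ[M_r]\le1+\mathrm{const}\cdot v\log(1/r)$. For compact $E\subset\partial A$, the set of $z$ for which $z+\mathrm{ran}_v$ meets $E$ has measure at most $M_r\,\leb(E^r)$. Taking expectations and letting $r\downarrow0$, we see that this measure is $\QQ$-a.s.\ zero.

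\ref{mu:iii}. By \ref{mu:ii}, $S$ misses the plane $\{t=u\}$. If one of the two parts is empty there is nothing to prove. Otherwise exactly one jump of $Y$ crosses the plane. Call its time $v_1$ and its size $\zeta$, and put $v_2=v-v_1$. By the Mecke formula \cite[Theorem~4.1]{LP}, summing over jumps amounts to integrating against $\dd v_1\Lambda(\dd\zeta)$, the paths before and after the jump being independent copies $Y^1,Y^2$ of $Y$, run for times $v_1,v_2$. The weight $e^{\gamma_v}$ splits into the weights of $Y^1$ and $Y^2$ and a factor that cancels the $e^{-t}$ in \eqref{eq:levy}. Change the variable $\zeta$ to $z'=z+Y^1_{v_1}+\zeta$. The measure of integration becomes
\[
(4\pi\,\dd z\,\dd v_1)\;p(\zeta)^2\;(4\pi\,\dd z'\,\dd v_2),
\]
as claimed. For $\bar\mu$ use instead the L\'evy measure $4\pi e^{-t}(4\pi t)^{-1}\dd t$ of $\gamma$.
\end{proof}

\begin{definition}
For an interval $I$ with endpoints $-\infty\le s<t\le\infty$, let $\HH_I=\HH_{s,t}$ consist of the $F\in\LL(\mu)$ that vanish unless $S\subset(s,t)\times\RR^2$. For $F\in\HH_{s,u}$ and $G\in\HH_{u,t}$ put
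\[
(F\diamond G)(S)=F(S^-)\,G(S^+)/p(S^-,S^+).
\]
\end{definition}

By Proposition~\ref{prop:mu}\ref{mu:iii}, $\diamond$ defines a unitary map of $\HH_{s,u}\otimes\HH_{u,t}$ onto $\HH_{s,t}$. The product is associative, and $\one_{\{\emptyset\}}$ is its unit.

\section{Chaos expansion}

This is the central section. The linear functionals of the flow are sent isometrically into $\LL(\mu)$, and the map is extended to their products over disjoint time intervals. These products are then shown to be total on both sides.

\begin{definition}
For real $s<t$ define $k^\theta_{s,t}(g,g')\in\HH_{s,t}$ by
\[
k^\theta_{s,t}(g,g')(S)=\begin{cases}\langle g,P_{t-s}g'\rangle,&S=\emptyset,\\[2pt] P_{t_--s}g(x_-)\;e^{\theta\ell(S)/2}\;P_{t-t_+}g'(x_+),&\emptyset\ne S\subset(s,t)\times\RR^2.\end{cases}
\]
It is square-integrable by \eqref{eq:integrable}.
\end{definition}

\begin{theorem}[Chaos expansion]\label{thm:chaos}
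There is a unique unitary map $\Psi$ of $\LL(\PP)$ onto $\LL(\mu)$ with the following properties.
\begin{enumerate}[(i)]
\item $\Psi1=\one_{\{\emptyset\}}$ and $\Psi Z_{s,t}(g,g')=k^\theta_{s,t}(g,g')$.
\item For $-\infty\le s<u<t\le\infty$, $\Psi$ maps $\LL(\FF_{s,t})$ onto $\HH_{s,t}$, and $\Psi(XX')=\Psi X\diamond\Psi X'$ for all $X\in\LL(\FF_{s,u})$ and $X'\in\LL(\FF_{u,t})$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus $M(E)=\Psi^{-1}\one_E$ is an orthogonal random measure on $\KK$, and every $X\in\LL(\PP)$ is $\int F\,\dd M$ for a unique $F\in\LL(\mu)$. Compare $k^\theta$ with \eqref{eq:wiener-kernel}: the factor $e^{\theta\ell/2}$ has taken the place of $\beta^{|S|/2}$. The moments of the flow grow very fast, and it is suggested in \cite[Section~1.4]{GT} that polynomial observables may fail to be dense. Proposition~\ref{prop:crp} shows that they are dense, once all time intervals are allowed.
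\end{remark}

The proof takes up the rest of the section. Let $\pi$ be a partition of a bounded interval into finitely many intervals. An \emph{elementary product} over $\pi$ is a random variable $\prod_{I\in\pi}X_I$ in which each $X_I$ is either $1$ or of the form $Z_I(g,g')$. Let $\VV_\pi$ be the closed span of these products, and write $\VV_I$ when $\pi=\{I\}$. By independence, $\VV_\pi=\bigotimes_{I\in\pi}\VV_I$.

Comparing \eqref{eq:cov} with \eqref{eq:density}, we see that the assignments $1\mapsto\one_{\{\emptyset\}}$ and $Z_I(g,g')\mapsto k^\theta_I(g,g')$ preserve scalar products. They extend to an isometry $\VV_I\to\HH_I$, under which the expectation becomes the value at $\emptyset$. Taking $\diamond$-products we get an isometry $\Psi_\pi:\VV_\pi\to\LL(\mu)$.

\subsection{Consistency}

\begin{lemma}\label{lem:ck}
Let $s<u<t$, and let $(e_n)_{n\ge1}$ be an orthonormal basis of $\LL(\RR^2)$ contained in $C_c(\RR^2)$. Then, in $\LL(\PP)$ and in $\LL(\mu)$ respectively,
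\[
Z_{s,t}(g,g')=\sum_nZ_{s,u}(g,e_n)Z_{u,t}(e_n,g'),\qquad k^\theta_{s,t}(g,g')=\sum_nk^\theta_{s,u}(g,e_n)\diamond k^\theta_{u,t}(e_n,g').
\]
Consequently $\FF_{s,t}=\FF_{s,u}\vee\FF_{u,t}$. Moreover, if $\pi'$ refines $\pi$, then $\VV_\pi\subset\VV_{\pi'}$ and $\Psi_{\pi'}$ extends $\Psi_\pi$.
\end{lemma}

\begin{proof}
We have $Z^\eps_{s,t}(g,g')=\langle a,b\rangle$, where $a=\int g(x)Z^\eps_{s,u}(x,\cdot)\dd x$ and $b=\int Z^\eps_{u,t}(\cdot,x')g'(x')\dd x'$ are independent random elements of $\LL(\RR^2)$. Let $J_n$ be the projection onto the orthogonal complement of $e_1,\dots,e_n$. For $Z^\eps$ the remainder of the first series after $n$ terms is $\langle a,J_nb\rangle$, and its second moment is
\[
\big\langle Q^\eps_{u-s}(g\otimes g),\,(J_n\otimes J_n)\,Q^\eps_{t-u}(g'\otimes g')\big\rangle .
\]
By \ref{it:convergence}, \ref{it:second} and Fatou's lemma, the second moment of the remainder for $Z$ is at most the same expression with $Q$ in place of $Q^\eps$. This tends to $0$ as $n\to\infty$.

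The second series is the isometric image of the first, so it converges in $\LL(\mu)$. We identify its sum pointwise. For fixed $S$, $k^\theta_{s,u}(g,e_n)(S^-)$ is the scalar product of $e_n$ with $P_{u-s}g$ if $S^-=\emptyset$, and with a multiple of $p((u,\cdot)-z_+(S^-))$ otherwise. The other factor is similar. By Parseval's identity, the semigroup property of $p$ and the additivity of $\ell$,
\[
\sum_nk^\theta_{s,u}(g,e_n)(S^-)\,k^\theta_{u,t}(e_n,g')(S^+)=p(S^-,S^+)\,k^\theta_{s,t}(g,g')(S),
\]
whether or not $S^-$ and $S^+$ are empty. This is the second identity.
\end{proof}

\subsection{Totality}

\begin{proposition}\label{prop:total}
Let $s<t$ be real. As $\pi$ runs over the partitions of $[s,t]$, the spaces $\Psi_\pi\VV_\pi$ have a dense union in $\HH_{s,t}$.
\end{proposition}

\begin{proof}
Write $\HH'_{s,t}$ for the closure of the union. It contains $\one_{\{\emptyset\}}$, and hence $\one_{\{S\ne\emptyset\}}k^\theta_{a,b}(g,g')$ for $s\le a<b\le t$. Given $\psi,\psi'\in C_c^\infty((s,t)\times\RR^2)$, put $g_a=(\partial_t-\frac12\Delta)\psi(a,\cdot)$ and $g'_b=(-\partial_t-\frac12\Delta)\psi'(b,\cdot)$. Duhamel's formula, applied at both ends, gives on $\{S\neq\emptyset\}$
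\[
\iint_{s<a<b<t}k^\theta_{a,b}(g_a,g'_b)\,\dd a\,\dd b=e^{\theta\ell/2}\psi(z_-)\psi'(z_+).
\]
The integrand is bounded in $\LL(\mu)$ by \eqref{eq:integrable}, so the right-hand side belongs to $\HH'_{s,t}$. Under $e^{\theta\ell}\mu$ the law of $(z_-,z_+)$ is locally finite. Therefore $\HH'_{s,t}$ contains every $F\in\HH_{s,t}$ for which $e^{-\theta\ell/2}F$ is, on $\{S\neq\emptyset\}$, a function of $(z_-,z_+)$.

Apply this to each interval of a partition $\pi$ and take $\diamond$-products. Let $\GG_\pi$ be the $\sigma$-field on $\KK$ that records which slabs $I\times\RR^2$, $I\in\pi$, are met by $S$, and the first and last point of $S$ in each of them. The denominators in the $\diamond$-products are $\GG_\pi$-measurable, and $\ell$ is additive. So $\HH'_{s,t}$ contains every $F\in\HH_{s,t}$ for which $e^{-\theta\ell/2}F$ is $\GG_\pi$-measurable.

Along the dyadic partitions the $\GG_\pi$ increase. The finite set of recorded points converges to $S$, because $S$ is the graph of a continuous function. Hence, up to null sets, the $\GG_\pi$ generate the Borel $\sigma$-field of $\{S\subset(s,t)\times\RR^2\}$. Martingale convergence under $e^{\theta\ell}\mu$ gives $\HH'_{s,t}=\HH_{s,t}$.
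\end{proof}

\begin{proposition}\label{prop:crp}
Let $s<t$ be real. As $\pi$ runs over the partitions of $[s,t]$, the spaces $\VV_\pi$ have a dense union in $\LL(\FF_{s,t})$.
\end{proposition}

\begin{proof}
It is enough to approximate $X=h(X_1,\dots,X_m)$, where $h\in C_c^\infty(\RR^m)$ and $X_i=Z_{s_i,t_i}(g_i,g_i')$ with $s\le s_i<t_i\le t$. We call the times $s_i,t_i$ marked, and use partitions $\pi$ that have all marked times among their endpoints.

For $I\in\pi$ let $\Pi_I$ be the orthogonal projection onto $\VV_I\otimes\LL(\FF_{I^c})$. These projections act on different tensor factors. So they commute, and on $\LL(\FF_{s,t})$ their product is the projection onto $\VV_\pi$. Therefore
\begin{equation}\label{eq:union}
\operatorname{dist}(X,\VV_\pi)^2\le\sum_{I\in\pi}\|X-\Pi_IX\|^2 .
\end{equation}
Fix $I$, and put $U=(\PP_{I^c}X_i)_{i\le m}$ and $V=(X_i-\PP_{I^c}X_i)_{i\le m}$. The range of $\Pi_I$ contains $\LL(\FF_{I^c})$, and by Lemma~\ref{lem:ck} it contains each $X_i$. It is stable under multiplication by bounded $\FF_{I^c}$-measurable variables. So it contains $h(U)+\nabla h(U)\cdot V$, and Taylor's formula gives
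\begin{equation}\label{eq:taylor}
\|X-\Pi_IX\|^2\le C_h\,\PP\big[\min(|V|^2,|V|^4)\big].
\end{equation}
Here $V_i=0$ unless $I\subset[s_i,t_i]$.

Take a small $\eta>0$. Choose $\pi$ so that the intervals adjacent to marked times have length $\eta$, and the others have length at most $\delta$. By \ref{it:fourth} and \eqref{eq:taylor}, the latter contribute at most $C_\eta\delta^{1/4}$ to \eqref{eq:union}. There are at most $4m$ of the former. For each of them the isometry $\Psi_\pi$ gives
\[
\|V_i\|^2=\mu\big[k^\theta_{s_i,t_i}(g_i,g_i')^2;\ S\text{ meets }I\times\RR^2\big].
\]
This tends to $0$ with $\eta$, because $\mu$-a.e.\ $S$ is a compact set missing the marked times. Let first $\delta\downarrow0$ and then $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
By Lemma~\ref{lem:ck} the isometries $\Psi_\pi$ are consistent under refinement. They are also consistent under enlargement of the partitioned interval, since $\one_{\{\emptyset\}}$ is the unit of $\diamond$. By Propositions~\ref{prop:total} and~\ref{prop:crp} their common extension maps $\LL(\FF_{s,t})$ unitarily onto $\HH_{s,t}$ for all real $s<t$. These spaces have dense unions in $\LL(\PP)$ and $\LL(\mu)$, which gives $\Psi$. The product rule holds for elementary products by construction, and in general by continuity. Uniqueness holds because the elementary products are total.
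\end{proof}

\section{Passage from the Wiener chaos}

So far only the Hilbert space has been identified. We now show that certain multiplication operators on $\LL(\mu)$ are limits of Markov operators of the white noise. This is what will give them a probabilistic meaning.

\subsection{Convergence of random variables and of operators}
For a function $f$ on $\Omega$ write $f^\eps=f(Z^\eps)$. Let $\DD$ consist of the continuous $f\in\LL(\PP)$ with $\|f^\eps\|\to\|f\|$. Since $f^\eps\to f$ in law, this condition says that the $(f^\eps)^2$ are uniformly integrable as $\eps\downarrow0$. Hence a Lipschitz function of finitely many elements of $\DD$ is again in $\DD$. By independence and \ref{it:second}, $\DD$ contains the elementary products. It is thus a dense subspace of $\LL(\PP)$.

\begin{definition}
For $X^\eps\in\LL(\WW)$ and $X\in\LL(\PP)$ write $X^\eps\conv X$ if for every $\eta>0$ there is $f\in\DD$ with $\|X-f\|<\eta$ and $\limsup_{\eps\downarrow0}\|X^\eps-f^\eps\|<\eta$.
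\end{definition}

\begin{lemma}\label{lem:conv}\leavevmode
\begin{enumerate}[(i)]
\item\label{conv:i} Every $X\in\LL(\PP)$ is the limit of some family $X^\eps$. If $X_i^\eps\conv X_i$ for $i\le m$, then $(Z^\eps,X^\eps_1,\dots,X^\eps_m)$ converges in law to $(Z,X_1,\dots,X_m)$, the scalar products converge, and $h(X_1^\eps,\dots,X_m^\eps)\conv h(X_1,\dots,X_m)$ for Lipschitz $h$.
\item\label{conv:ii} Suppose that $\limsup\|X^\eps\|\le\|X\|$. Suppose also that, for a total set of $X'\in\LL(\PP)$, there are $X'^\eps\conv X'$ with $\langle X^\eps,X'^\eps\rangle\to\langle X,X'\rangle$. Then $X^\eps\conv X$.
\item\label{conv:iii} Let $T_\eps$ and $T$ be self-adjoint contractions of $\LL(\WW)$ and $\LL(\PP)$. Suppose that $\langle f_1^\eps,T_\eps^nf_2^\eps\rangle\to\langle f_1,T^nf_2\rangle$ for $n=1,2$ and all elementary products $f_1,f_2$ over a common partition. Then $X^\eps\conv X$ implies $T_\eps X^\eps\conv TX$.
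\end{enumerate}
\end{lemma}

\begin{proof}
\ref{conv:i}. Take $f_n\in\DD$ converging to $X$. Choose $\eps_n\downarrow0$ so that $\|f_n^\eps-f_j^\eps\|\le\|f_n-f_j\|+1/n$ for $j\le n$ and $\eps\le\eps_n$, and put $X^\eps=f_n^\eps$ for $\eps_{n+1}<\eps\le\eps_n$. The other assertions hold in $\DD$ and extend by approximation.

\ref{conv:ii}. Expanding the square gives $\limsup\|X^\eps-X'^\eps\|\le\|X-X'\|$ for $X'$ in a dense subspace.

\ref{conv:iii}. Let $X^\eps\conv X$ and $X'^\eps\conv X'$. Both limits can be approximated by linear combinations of elementary products over one partition, and $\|X^\eps-f^\eps\|\to\|X-f\|$ for $f\in\DD$. So $\langle X'^\eps,T_\eps^nX^\eps\rangle\to\langle X',T^nX\rangle$ for $n=1,2$. Taking $n=2$ and $X'^\eps=X^\eps$ gives $\|T_\eps X^\eps\|\to\|TX\|$. Now apply \ref{conv:ii}.
\end{proof}

\subsection{Conditional expectations and the number operator}

\begin{definition}
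For $A\in\Dom$ and $\tau\in[0,\infty)$ put
\[
E_A=\Psi^{-1}\one_{\{S\subset A\}}\Psi,\qquad U_\tau=\Psi^{-1}e^{-\tau\ell}\,\Psi .
\]
Let $U_\infty$ be the expectation. Since $\ell>0$ off $\emptyset$, $U_\tau\to U_\infty$ strongly as $\tau\to\infty$.
\end{definition}

\begin{theorem}\label{thm:limit}
Let $X^\eps\conv X$.
\begin{enumerate}[(i)]
\item\label{limit:i} $\WW_AX^\eps\conv E_AX$ for every $A\in\Dom$.
\item\label{limit:ii} If $\rho_\eps\in[0,1]$ and $2|\log\eps|(1-\rho_\eps)\to\tau\in[0,\infty]$, then $\rho_\eps^{\NN}X^\eps\conv U_\tau X$.
\end{enumerate}
\end{theorem}

\begin{remark}
So $\ell$ is the order of the Wiener chaos, divided by $2|\log\eps|$. This scale was found in \cite[Section~1.3]{GT} for the covariance of linear functionals; see also \cite{CD} for the noise sensitivity of the polymer model.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Assume first that $\tau<\infty$. We use Lemma~\ref{lem:conv}\ref{conv:iii}. All the operators in question fix the constants and factorize over time intervals, and their squares are of the same form. So it is enough to prove that
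\begin{equation}\label{eq:matrix}
\big\langle Z^\eps_{s,t}(g_1,g_1'),T_\eps Z^\eps_{s,t}(g_2,g_2')\big\rangle\to\big\langle Z_{s,t}(g_1,g_1'),TZ_{s,t}(g_2,g_2')\big\rangle ,
\end{equation}
and we may take the four test functions non-negative.

For $T_\eps=\rho_\eps^\NN$, \eqref{eq:wiener-kernel} shows that the left-hand side is the mixed second moment with coupling $\rho_\eps\beta_\eps(\theta)=\beta_\eps(\theta-\tau+o(1))$. By \ref{it:second} it converges to $\langle k^{\theta-\tau}_{s,t}(g_1,g_1'),k^{\theta-\tau}_{s,t}(g_2,g_2')\rangle$, which is the right-hand side.

Now let $T_\eps=\WW_A$. Let $\nu^\eps$ be the measure on finite sets whose density is the product of the two coefficients \eqref{eq:wiener-kernel}, and let $\nu=k^\theta_{s,t}(g_1,g_1')k^\theta_{s,t}(g_2,g_2')\,\mu$. Then \eqref{eq:matrix} reads $\nu^\eps(S\subset A)\to\nu(S\subset A)$. The indicator of $\{S\subset A\}$ is continuous at every $S$ that misses $\partial A$. By Proposition~\ref{prop:mu}\ref{mu:ii} it therefore suffices to show that $\nu^\eps\to\nu$ weakly on $\KK$.

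\emph{Reduction to sets of times.} The product of the two coefficients involves independent Brownian motions $B^1,B^2$. The processes $C=(B^1+B^2)/2$ and $D=B^1-B^2$ are independent as well. For $\chi$ bounded and Lipschitz on $\KK$, and $T\subset[s,t]$ compact, put
\[
H(q,T,q')=\int\dd c\;g_1(c+\tfrac q2)g_2(c-\tfrac q2)\,\QQ\Big[g_1'(C_t+\tfrac{q'}2)g_2'(C_t-\tfrac{q'}2)\,\chi\big(\{(u,C_u):u\in T\}\big)\,\Big|\,C_s=c\Big].
\]
This is a continuous function of compact support. A point $(u,y)$ contributes to $\nu^\eps$ the factor $\beta\varphi^\eps(B^1_u-y)\varphi^\eps(B^2_u-y)$. This factor vanishes unless $|y-C_u|=O(\eps)$, and its integral in $y$ is $\beta\Phi^\eps(D_u)$. The masses of the $\nu^\eps$ are bounded, so $\nu^\eps[\chi]=\kappa^\eps[H]+O(\eps)$, where
\[
\kappa^\eps[H]=\int\dd q\;\QQ\Big[\sum_{n\ge0}\int_{s<u_1<\dots<u_n<t}H(q,\{u_1,\dots,u_n\},D_t)\prod_{j\le n}\beta\Phi^\eps(D_{u_j})\,\dd u_j\,\Big|\,D_s=q\Big].
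\]
By \eqref{eq:centre} and the definition of $\mu$ we have likewise $\nu[\chi]=\kappa[H]$, where $\kappa$ has density
\[
p_{2(t-s)}(q'-q)\ \text{ at }T=\emptyset,\qquad p_{2(\min T-s)}(q)\,p_{2(t-\max T)}(q')\ \text{ at }\emptyset\ne T\subset(s,t),
\]
with respect to $\dd q\,\bar\mu(\dd T)\,\dd q'$. It remains to show that $\kappa^\eps\to\kappa$ vaguely.

\emph{Convergence of the sets of times.} Partition $[s,t]$ into consecutive intervals $I_1,\dots,I_m$. Let $J\subset\{1,\dots,m\}$, and let $h,h'\in C_c(\RR^2)$ be non-negative. By the Feynman--Kac formula,
\[
\kappa^\eps\big[h(q)h'(q');\ T\subset\textstyle\bigcup_{j\in J}I_j\big]=\langle h,O_1\cdots O_mh'\rangle,
\]
where $O_j=R^\eps_{|I_j|}$ for $j\in J$ and $O_j=P_{2|I_j|}$ otherwise. The same formula holds for $\kappa$, with $R$ in place of $R^\eps$. For $m=1$ this is the definition of $j^\theta$. For general $m$ it follows from Proposition~\ref{prop:mu}\ref{mu:iii} for $\bar\mu$, because $\int p_{2a}(q)p_{2b}(q)\dd q=1/(4\pi(a+b))$. By the strong convergence in \ref{it:second}, these quantities converge.

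By inclusion-exclusion, the weighted masses of the cells $\{T\text{ meets }I_j\text{ exactly for }j\in J\}$ converge too. The diameter of each cell is at most the mesh of the partition. Hence $\kappa^\eps[h\otimes f\otimes h']\to\kappa[h\otimes f\otimes h']$ for every continuous function $f$ of $T$. Vague convergence follows from the Stone--Weierstrass theorem.

Finally let $\tau=\infty$. The norm $\|\rho^\NN X^\eps-\WW[X^\eps]\|$ increases with $\rho$. Along $\rho=\rho_\eps$ its upper limit is therefore at most $\|U_{\tau'}X-\PP[X]\|$ for every finite $\tau'$, so it is zero.
\end{proof}

\section{The space-time noise}

The projections $E_A$ turn out to be the conditional expectations of a black noise. The same noise is then found for every value of the parameter.

\subsection{Factorization and blackness}

\begin{theorem}\label{thm:noise}
For every $A\in\Dom$ there is a $\sigma$-field $N_A$ with $E_A=\PP_{N_A}$. These $\sigma$-fields have the following properties.
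\begin{enumerate}[(i)]
\item\label{noise:i} With the translations $\Theta$, they form a black noise over $\RR^3$, and $N_{(s,t)\times\RR^2}=\FF_{s,t}$.
\item\label{noise:ii} $((\KK,\mu);\Psi)$ is a spectral resolution of this noise, in which the spectral set of $N_A$ is $\{S\subset A\}$. The spectrum is simple.
\item\label{noise:iii} $N_A$ is generated by the variables $E_AZ_{s,t}(g,g')$. These are the limits in law, jointly with $Z$, of the solutions of \eqref{eq:she} with $\one_A\xi$ in place of $\xi$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \ref{noise:iii}, the flow determines what it would have been had the disorder been switched off outside $A$. By \ref{noise:i}, it can be recovered from the two flows obtained in this way from $A$ and from $A^c$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
By Theorem~\ref{thm:limit}\ref{limit:i}, $X$ is in the range of $E_A$ if and only if $X^\eps\conv X$ for some $\xi|_A$-measurable family $X^\eps$. By Lemma~\ref{lem:conv}\ref{conv:i} this range is stable under $|\cdot|$, and it contains the constants. By \ref{it:conventions} it is $\LL(N_A)$ for a $\sigma$-field $N_A$. Independence survives convergence in law, so $N_A$ and $N_B$ are independent when $A\cap B=\emptyset$.

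\ref{noise:i}. From $E_{A\cap B}=E_AE_B$ we get $N_{A\cap B}=N_A\cap N_B$. Theorem~\ref{thm:chaos} gives $N_{(s,t)\times\RR^2}=\FF_{s,t}$. The bounded domains generate everything because $S$ is compact. The operator $\Psi\Theta_h\Psi^{-1}$ is translation by $h$, as one sees on elementary products; so $\Theta_hN_A=N_{A+h}$.

To prove that $N_{A\cup B}\subset N_A\vee N_B$ we may assume that $A$ and $B$ are disjoint. By Proposition~\ref{prop:mu}\ref{mu:ii}, for $\mu$-a.e.\ $S\subset A\cup B$ the sets $S\cap A$ and $S\cap B$ are compact. As $S$ is a graph, their projections onto the time axis are disjoint, hence at a positive distance from each other. So, for every fine enough dyadic partition $\pi$ of a long enough interval, the part of $S$ over each $I\in\pi$ lies wholly in $A$ or wholly in $B$. It follows that $\Psi\LL(N_{A\cup B})$ is spanned by $\diamond$-products of functions $F_I\in\HH_I$, each carried by $\{S\subset A\}$ or by $\{S\subset B\}$. Under $\Psi^{-1}$ such a product becomes a product of variables that are each $N_A$-measurable or $N_B$-measurable. This proves the inclusion, and the reverse one is clear.

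Suppose that $X=E_AX+E_{A^c}X$ for all $A$. Then $\Psi X$ vanishes at $\emptyset$, and at $\mu$-a.e.\ $S$ with points on both sides of some rational time. Since $t_-<t_+$ for $\mu$-a.e.\ $S\neq\emptyset$, we get $X=0$. So the noise is black.

\ref{noise:ii}. The sets $\{S\subset A\}$, with $A$ a finite union of open boxes with rational corners, generate the Borel $\sigma$-field of $\KK$. So the $\Psi E_A\Psi^{-1}$ generate all of $\mathrm{L}^\infty(\mu)$, which is maximal abelian on $\LL(\mu)$.

\ref{noise:iii}. The images under $E_A$ of the elementary products are total in $\LL(N_A)$. They are products of variables $E_AZ_I(g,g')$, since $E_A$ factorizes over time intervals. The solution of \eqref{eq:she} driven by $\one_A\xi$ is $\WW_AZ^\eps$, so the last assertion follows from Theorem~\ref{thm:limit}\ref{limit:i} and Lemma~\ref{lem:conv}\ref{conv:i}.
\end{proof}

\subsection{One noise for all values of the parameter}

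\begin{theorem}\label{thm:theta}
For $\theta'\in\RR$ put $Z^{\theta'}_{s,t}(g,g')=\Psi^{-1}k^{\theta'}_{s,t}(g,g')$.
\begin{enumerate}[(i)]
\item\label{theta:i} These variables define an $\mathrm{SHF}(\theta')$ under $\PP$. For any $\theta_1,\dots,\theta_m$, the solutions $Z^{\eps,\theta_1},\dots,Z^{\eps,\theta_m}$, driven by the same white noise, converge jointly in law to $Z^{\theta_1},\dots,Z^{\theta_m}$.
\item\label{theta:ii} The flow $Z^{\theta'}$ has the same $\sigma$-fields $\FF_{s,t}$ as $Z$, the same map $\Psi$, and the same noise $N$.
\item\label{theta:iii} Let $\pi_n$ be the partition of $[s,t]$ into $n$ equal intervals, and let $\lambda_n=1+(\theta'-\theta)/(2\log n)$. Then, in $\LL(\PP)$,
\[
Z^{\theta'}_{s,t}(g,g')=\lim_{n\to\infty}\prod_{I\in\pi_n}\big(\PP_{I^c}+\lambda_n(1-\PP_{I^c})\big)\,Z_{s,t}(g,g').
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By Lemma~\ref{lem:ck}, the expression in \ref{theta:iii} is the composition of the kernels $P_{|I|}+\lambda_n(Z_I-P_{|I|})$. Thus the parameter is changed by rescaling the fluctuation of each short increment slightly. Clark and Tsai \cite{CT} obtain the law at a larger parameter from the one at a smaller parameter by a Gaussian multiplicative chaos, which uses additional randomness. Here none is used, and the parameter may move in either direction.
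\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
\ref{theta:i}. Put $X^\eps=Z^{\eps,\theta'}_{s,t}(g,g')$ and $X=Z^{\theta'}_{s,t}(g,g')$. We claim that $X^\eps\conv X$. Let $\rho_\eps^2$ be the ratio of the smaller to the larger of $\beta_\eps(\theta)$ and $\beta_\eps(\theta')$. Then $2|\log\eps|(1-\rho_\eps)\to\tau:=|\theta-\theta'|/2$.

If $\theta'\le\theta$, then $X^\eps=\rho_\eps^\NN Z^\eps_{s,t}(g,g')$ by \eqref{eq:wiener-kernel}, and $X=U_\tau Z_{s,t}(g,g')$. The claim follows from Theorem~\ref{thm:limit}\ref{limit:ii}.

If $\theta'>\theta$, then $\rho_\eps^\NN X^\eps=Z^\eps_{s,t}(g,g')$ and $U_\tau X=Z_{s,t}(g,g')$. For $f\in\DD$ we have $\rho_\eps^\NN f^\eps\conv U_\tau f$ and
\[
\langle X^\eps,\rho_\eps^\NN f^\eps\rangle=\langle Z^\eps_{s,t}(g,g'),f^\eps\rangle\to\langle X,U_\tau f\rangle .
\]
The $U_\tau f$ are total, and $\|X^\eps\|\to\|X\|$ by \ref{it:second}. So Lemma~\ref{lem:conv}\ref{conv:ii} gives the claim.

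By \ref{it:convergence} at the parameter $\theta'$, the variables $Z^{\theta'}_{s,t}(g,g')$ therefore have the joint laws of an $\mathrm{SHF}(\theta')$. Countably many evaluations separate the points of the Polish space $\Omega$, so these variables are the evaluations of a random element of $\Omega$. Joint convergence follows from Lemma~\ref{lem:conv}\ref{conv:i} and the tightness of the marginals.

\ref{theta:ii}. The elementary products of $Z^{\theta'}$ over $[s,t]$ are mapped by $\Psi$ to $\diamond$-products of the functions $k^{\theta'}$. These are total in $\HH_{s,t}$, by Proposition~\ref{prop:total} at the parameter $\theta'$. So the $\sigma$-fields $\FF_{s,t}$ agree. The maps $\Psi$ agree by the uniqueness in Theorem~\ref{thm:chaos}, and $N$ is defined from $\Psi$.

\ref{theta:iii}. Under $\Psi$ the product of operators is multiplication by $\lambda_n^{K_n}$, where $K_n(S)$ is the number of intervals of $\pi_n$ over which $S$ has a point. Let $\nu$ be the finite measure $k^\theta_{s,t}(g,g')^2\mu$. It suffices to show that $K_n/\log n\to\ell$ in $\nu$-measure, and that $\sup_{n\ge2}\nu[e^{aK_n/\log n}]<\infty$ for every $a>0$.

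Put $\delta=(t-s)/n$. For $S\ne\emptyset$, $K_n-1$ is the number of gaps that contain a point of the grid. So $K_n=1+n_\delta+m_\delta$, where $m_\delta$ counts such gaps of length at most $\delta$. A gap of length $l\le\delta$ contains a grid point for a fraction at most $l/\delta$ of the starting times $t_-\in(s,t)$. For given $v$ the mean of $m_\delta$, over $t_-$ and $\QQ$, is thus at most $v\int_0^\delta(l/\delta)\,\dd l/l=v$. With Proposition~\ref{prop:mu}\ref{mu:i} this gives the convergence in measure.

The long gaps cut the set of times into $n_\delta+1$ pieces, and a piece of diameter $L$ spans at most $1+L/\delta$ grid points. Therefore $K_n\le2+2\sum_{w\le v}\min(1,\Delta\gamma_w/\delta)$. By the exponential formula for Poisson processes, $\QQ[e^{2aK_n/\log n}]\le e^{C_a(1+v)}$. On the support of $\nu$ we have $\gamma_v\le t-s$, an event of $\QQ$-probability at most $(t-s)^v/\Gamma(v+1)$. By the Cauchy--Schwarz inequality,
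\[
\nu[e^{aK_n/\log n};S\neq\emptyset]\le\mathrm{const}\int_0^\infty e^{(\theta+C_a)v}\Big(\frac{(t-s)^v}{\Gamma(v+1)}\Big)^{1/2}\dd v<\infty.\qedhere
\]
\end{proof}

No single flow is scale invariant, since scaling shifts $\theta$. The noise is.

\begin{corollary}\label{cor:scaling}
Let $\delta_r(t,x)=(rt,\sqrt r\,x)$ for $r>0$. There is a group $(\Theta^r)_{r>0}$ of automorphisms of $\PP$ with $\Theta^rN_A=N_{\delta_rA}$ for all $A\in\Dom$.
\end{corollary}

\begin{proof}
By \ref{it:convergence} and Theorem~\ref{thm:theta}, $r^{-1}Z^{\theta-\log r}_{rs,rt}(g_r,g'_r)$ is an $\mathrm{SHF}(\theta)$ that generates everything. Let $\Theta^r$ be the automorphism that sends $Z$ to this flow.

On $[0,v]$ the law of $r\gamma$ has density $r^{-v}e^{(1-1/r)\gamma_v}$ with respect to the law of $\gamma$ (cf.\ \cite{TVY}). With Brownian scaling this gives $(\delta_r)_\star\mu=r^{-2-\ell}\mu$ off $\emptyset$. So we get a group of unitary operators on $\LL(\mu)$ by setting $D_rF(\emptyset)=F(\emptyset)$, and $D_rF(S)=r^{-1-\ell(S)/2}F(\delta_r^{-1}S)$ otherwise. Since $p\circ\delta_r=p/r$, the operator $D_r$ respects $\diamond$. It sends $k^\theta_{s,t}(g,g')$ to $r^{-1}k^{\theta-\log r}_{rs,rt}(g_r,g'_r)$. Hence $\Psi\Theta^r=D_r\Psi$ on elementary products, and so everywhere. The assertion follows.
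\end{proof}

\begin{question}
What is the noise completion, in the sense of \cite[Theorem~1.7]{Ts14}, of $\{N_A:A\in\Dom\}$? One expects an answer in terms of the sets that $Y$ enters and leaves only finitely often in finite time.
\end{question}

\section{Self-joinings}

Since the spectrum is simple, the operator of a self-joining is a multiplication by a spectrally multiplicative map. A description of such maps, for a general noise, is asked for in \cite[Subsection~7.1]{V}. For our noise we find all those that are translation invariant.

\begin{definition}
The \emph{operator} of a coupling of two copies $Z^1,Z^2$ of $Z$ is the contraction $U$ of $\LL(\PP)$ for which $\langle X,UX'\rangle$ is the mean of $X(Z^1)X'(Z^2)$. It determines the coupling. The coupling is a \emph{self-joining} of the noise (cf.\ \cite[Subsection~7.3]{V}) if, for all $A\in\Dom$, the two copies of $N_A$ are jointly independent of the two copies of $N_{A^c}$. Equivalently,
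\begin{equation}\label{eq:joining}
\langle X_1X_2,U(X_1'X_2')\rangle=\langle X_1,UX_1'\rangle\langle X_2,UX_2'\rangle,\qquad X_1,X_1'\in\LL(N_A),\quad X_2,X_2'\in\LL(N_{A^c}).
\end{equation}
It is \emph{homogeneous} if $U$ commutes with the translations $\Theta_h$.
\end{definition}

\begin{theorem}\label{thm:joinings}\leavevmode
\begin{enumerate}[(i)]
\item\label{join:i} $(U_\tau)_{\tau\ge0}$ is a symmetric and mixing Markov semigroup. Let $\xi$ evolve by the stationary Ornstein--Uhlenbeck dynamics, with correlation $\exp(-\tau/(2|\log\eps|))$ at lag $\tau$. Then the resulting evolution of $Z^\eps$ converges, in finite-dimensional distributions, to the stationary Markov process with semigroup $(U_\tau)$.
\item\label{join:ii} The operators of the homogeneous self-joinings are exactly the $U_\tau$, $\tau\in[0,\infty]$.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{join:i}. The Ornstein--Uhlenbeck operators are the $\rho^\NN$, and they preserve positivity. If $X\ge0$ and $X^\eps\conv X$, then also $|X^\eps|\conv X$. So $U_\tau X\ge0$ by Theorem~\ref{thm:limit}\ref{limit:ii}. Mixing is the convergence $U_\tau\to U_\infty$. For bounded continuous $f_0,\dots,f_m$ on $\Omega$, the finite-dimensional distributions are given by $\WW[f_0^\eps\,\rho_1^\NN(f_1^\eps\,\rho_2^\NN(f_2^\eps\cdots))]$, with $\rho_j$ the correlation at the $j$-th lag $\tau_j$. Multiplication is Lipschitz on bounded sets. Applying Theorem~\ref{thm:limit}\ref{limit:ii} and Lemma~\ref{lem:conv}\ref{conv:i} alternately, we get the limit $\PP[f_0U_{\tau_1}(f_1U_{\tau_2}(f_2\cdots))]$.

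\ref{join:ii}. The operators $\rho^\NN$ satisfy the analogue of \eqref{eq:joining} for white noise. Bounded elements of $\LL(N_A)$ are limits of uniformly bounded $\xi|_A$-measurable families, so $U_\tau$ satisfies \eqref{eq:joining}. It commutes with translations because $\ell$ is translation invariant.

Conversely, let $U$ be the operator of a homogeneous self-joining. By \eqref{eq:joining} it is the tensor product of its compressions to $\LL(N_A)$ and $\LL(N_{A^c})$. These compressions and their adjoints fix $1$, so $U$ commutes with $E_A$. By Theorem~\ref{thm:noise}\ref{noise:ii}, $\Psi U\Psi^{-1}$ is multiplication by a function $\chi$, with $|\chi|\le1$ and $\chi(\emptyset)=1$. Taking $A=\{t<0\}$ and using Theorem~\ref{thm:chaos}, we get
\begin{equation}\label{eq:mult}
\chi(S)=\chi(S^-)\chi(S^+)\quad\text{for $\mu$-a.e.\ }S,
\end{equation}
the cut being at time $0$.

By homogeneity and Fubini's theorem, $\chi$ does not depend on the starting point $z$ in \eqref{eq:mu}. We write it as $\chi_v(\omega)$, where $\omega$ is the Poisson process of the jumps of $Y$ on $(0,v)$, of intensity $\dd w\,\Lambda(\dd\zeta)$. Any given jump straddles time $0$ for a set of starting points of positive measure. Hence \eqref{eq:mult} and the Mecke formula give, for a.e.\ $(v,\omega,w,\zeta)$,
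\begin{equation}\label{eq:addone}
\chi_v(\omega+\delta_{(w,\zeta)})=\chi_w(\omega^-)\,\chi_{v-w}(\omega^+).
\end{equation}
Here $\omega^-$ is the part of $\omega$ before $w$, and $\omega^+$ is the part after $w$, shifted back to the origin. The right-hand side does not involve $\zeta$.

Fix a typical $v$. Let $L_n$ be the set of $\zeta$ whose time coordinate lies in $(4^{-n},2^{-n})$, so that $\Lambda(L_n)\to\infty$. Let $\omega_n$ be $\omega$ with one independent point added, drawn from the normalized intensity on $(0,v)\times L_n$. By the Mecke formula the law of $\omega_n$ has density $\omega((0,v)\times L_n)/(v\Lambda(L_n))$ with respect to the law of $\omega$. This density tends to $1$ in $\mathrm{L}^1$. A function of the jumps whose time coordinate exceeds a fixed positive number takes the same value at $\omega_n$ and at $\omega$, once $n$ is large. Approximating $\chi_v$ in $\mathrm{L}^1$ by such functions, bounded by $1$, we obtain
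\[
\QQ\big[|\chi_v(\omega_n)-\chi_v(\omega)|\big]\to0 .
\]
By \eqref{eq:addone} the left-hand side does not depend on $n$, so it is zero. Using \eqref{eq:addone} again, $\chi_v(\omega+\delta_{(w,\zeta)})=\chi_v(\omega)$ for a.e.\ $(\omega,w,\zeta)$. By the Poincar\'e inequality for Poisson processes \cite[Theorem~18.7]{LP}, $\chi_v$ is a.s.\ equal to a constant $c(v)$.

Now \eqref{eq:addone} says that $c(v_1+v_2)=c(v_1)c(v_2)$ a.e. So the Laplace transform of $c$ satisfies $\hat c(a)-\hat c(b)=(b-a)\hat c(a)\hat c(b)$ for $a,b>0$. Either $\hat c=0$, or $\hat c(a)=1/(a+\tau)$ for a constant $\tau$, and then $\tau\ge0$ because $|c|\le1$. Thus $U=U_\infty$ or $U=U_\tau$.
\end{proof}

\begin{corollary}\leavevmode
\begin{enumerate}[(i)]
\item A translation invariant $\sigma$-field $\GG$ such that $\GG=(\GG\cap N_A)\vee(\GG\cap N_{A^c})$ for all $A\in\Dom$ is either trivial or everything.
\item An automorphism of $\PP$ that commutes with the translations and preserves every $N_A$ is the identity.
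\end{enumerate}
\end{corollary}

\begin{proof}
The projection $\PP_\GG$ is the operator of a homogeneous self-joining, and so is the unitary operator of such an automorphism. The only projections among the $U_\tau$ are $U_0$ and $U_\infty$, and the only unitary operator is $U_0$.
\end{proof}

\end{document}
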